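# Hecke–Rogers sums and complex multiplication for the mock theta functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garvan, and Ji and Zhao, expanded products of universal mock theta functions and theta functions as indefinite double sums. We use sums of this kind to determine the values of completed mock theta functions at imaginary quadratic points. After division by $\eta$, these values are linear combinations of normalized elliptic logarithms of algebraic points. The rational points of every CM elliptic curve over $\mathbb Q$ of analytic rank one arise in this way. We also bound the class number at any point where the value is algebraic. Together with the recent zero-free half-plane for Dirichlet $L$-functions, the bound shows that a mock theta function with nonzero shadow has transcendental values for all but finitely many discriminants.

## 1. Introduction

The subject of this paper is the values of mock theta functions at imaginary quadratic points. Our starting point is the family of Hecke–Rogers identities for the universal mock theta functions [8, 9]

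$$g_2(z;q)=\sum_{n\ge0}\frac{(-q;q)_nq^{n(n+1)/2}}{(z;q)_{n+1}(q/z;q)_{n+1}},\qquad g_3(z;q)=\sum_{n\ge0}\frac{q^{n(n+1)}}{(z;q)_{n+1}(q/z;q)_{n+1}},$$

$$K(z;q)=\sum_{n\ge0}\frac{(-1)^n(q;q^2)_nq^{n^2}}{(zq^2;q^2)_n(q^2/z;q^2)_n}.$$

We write $(a;q)_n=\prod_{j=0}^{n-1}(1-aq^j)$, $e(x)=e^{2\pi ix}$ and $q=e(\tau)$, where $\tau$ lies in the upper half-plane $\mathbb H$ and $y=\operatorname{Im}\tau$.

Garvan [8] found that multiplication by a theta product turns these functions, in suitable normalizations, into indefinite double sums. Ji and Zhao [10] derived his identities from the Bailey transform. They showed, for example, that

$$(z;q)_\infty(q/z;q)_\infty(q;q)_\infty\, g_2(z;q)=\sum_{n\ge 2m\ge0}(-1)^{m+n}z^{n-2m}q^{\binom{n+1}2-m^2}+\sum_{n\ge 2m>0}(-1)^{m+n}z^{2m-n-1}q^{\binom{n+1}2-m^2}.$$

The theta products in such identities have a classical arithmetic theory. Call $\tau\in\mathbb H$ a *CM point* if it is imaginary quadratic, and let $\eta(\tau)=q^{1/24}(q;q)_\infty$. If $f$ is a modular form of weight $1/2$ with algebraic coefficients, then $f(\tau)/\eta(\tau)$ is algebraic at every CM point. Ramanujan's class invariants are examples. We ask what replaces this statement when $f$ is a mock theta function.

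A function $\varphi:\mathbb Q\to\mathbb Q^{\rm ab}$ has *level $N$* if it is supported on $N^{-1}\mathbb Z$ and has period $N$. For such a function put

$$\theta_\varphi(\tau)=\sum_x\varphi(x)q^{x^2/2},\qquad R_\varphi(\tau)=\sum_x\varphi(x)\operatorname{sgn}(x)\operatorname{erfc}\big(\sqrt{2\pi y}\,|x|\big)q^{-x^2/2}.$$

Let $F$ be a Laurent series in a root of $q$, with coefficients in $\mathbb Q^{\rm ab}$, that converges on $\mathbb H$. We call $F$ a *mock theta function* if there are an odd $\varphi$ and a rational $t>0$ with the following property. For the *completion*

$$\widehat F(\tau)=F(\tau)-R_\varphi(t\tau),$$

the quotient $\widehat F/\eta$ is invariant under a congruence subgroup and grows at most exponentially at the cusps. The *shadow* of $F$ is $\sum\varphi(x)xq^{tx^2/2}$, and it may be zero.

This is Zagier's definition [23], with cyclotomic coefficients. After the usual normalizations it covers Ramanujan's examples and the specializations of $g_2,g_3,K$ at torsion points [3, 9, 24]. At a CM point we call $\widehat F(\tau)/\eta(\tau)$ the *singular value* of $F$.

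Let $\mathbb K$ be an imaginary quadratic field. Let $E$ be an elliptic curve over $\overline{\mathbb Q}$ with complex multiplication by $\mathbb K$, let $\omega_E\neq0$ be an invariant differential over $\overline{\mathbb Q}$, and let $\Omega$ be a nonzero period of $\omega_E$. An *elliptic logarithm* of a point $P$ is a value of $\int_0^P\omega_E$. A *theta series of $\mathbb K$* is a series

$$\Theta(w)=\sum_{\lambda\in\mathbb K}W(\lambda)\,\bar\lambda\, e(c|\lambda|^2w),$$

where $c\in\mathbb Q_{>0}$ and $W:\mathbb K\to\overline{\mathbb Q}$ is supported on a lattice and periodic under a sublattice. We put $I(\Theta,\rho)=2\pi i\int_{i\infty}^\rho\Theta(w)\,dw$.

Our first theorem identifies the singular values.

**Theorem 1.1.** *Let $\tau\in\mathbb K\cap\mathbb H$. For every mock theta function $F$ we have*

$$\frac{\widehat F(\tau)}{\eta(\tau)}=\frac{\beta_1u_1+\cdots+\beta_ru_r}{\Omega},$$

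*where the $\beta_j$ are algebraic and the $u_j$ are elliptic logarithms of points of $E(\overline{\mathbb Q})$. More precisely, let $V(\tau)$ be the $\overline{\mathbb Q}$-span of the singular values at $\tau$ of all mock theta functions. Then $V(\tau)$ is spanned by $1$ and the numbers $I(\Theta,\rho)/\Omega$, where $\Theta$ is a theta series of $\mathbb K$ and $\rho\in\mathbb K\cap\mathbb H$.*

The points that occur include generators of Mordell–Weil groups.

**Theorem 1.2.** *Suppose that $E$ is defined over $\mathbb Q$ and that $L(E,s)$ has a simple zero at $s=1$. If $u$ is an elliptic logarithm of a point of $E(\mathbb Q)$, then $u/\Omega\in V(\tau)$ for every $\tau\in\mathbb K\cap\mathbb H$.*

Here is a numerical illustration, which we neither prove exactly nor use. Let $H=2q^{-1/8}(-1+45q+231q^2+\cdots)$ be the mock theta function of Mathieu moonshine [5]. The CM curve $Y^2+Y=X^3-X^2-7X+10$ has real period $\Omega\approx4.8024$, and its generator $(4,5)$ has logarithm $\pm u$ with $u\approx0.5497$. At $\tau=(1+\sqrt{-11})/2$, the two numbers

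$$e^{\pi i/6}\,\frac{\widehat H(\tau)}{\eta(\tau)}\qquad\text{and}\qquad 8\sqrt{11}\,\Big(\frac{6u}{\Omega}-1\Big)$$

are both $-8.310$ to three decimals.

Our main theorem says that the logarithms almost never cancel. Write $h(D)$ for the class number of the order of discriminant $D$.

**Theorem 1.3.** *Let $F$ be a mock theta function with nonzero shadow. Call $D$ exceptional if the singular value of $F$ is algebraic at some CM point of discriminant $D$. There are constants $C$ and $M$, depending only on $F$, such that every exceptional $D$ satisfies*

$$h(D)\le Cp^2\quad\text{for all primes } p\equiv1\ (\mathrm{mod}\ M)\text{ with }\Big(\frac Dp\Big)=1. \tag{1.1}$$

*Consequently:*

(a) *each imaginary quadratic field has only finitely many exceptional discriminants;*

(b) *there are only finitely many exceptional discriminants in all.*

Part (b) uses the theorem that no Dirichlet $L$-function vanishes for $\operatorname{Re}s>7/8$, from the recent preprint [16]. Any fixed half-plane $\operatorname{Re}s>1-\delta$ would do. Nothing else in the paper depends on [16].

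For particular functions the method gives exact statements. Both $H$ and $q^{-1/8}K(-1;q)$ have a nonzero multiple of $\eta^3$ as shadow [5]. Here $K(-1;q)$ is Ramanujan's second order mock theta function $\mu(q)$.

**Theorem 1.4.** *Let the shadow of $F$ be a nonzero multiple of $\eta^3$. Then the singular value of $F$ is transcendental at every CM point of discriminant $D\equiv\pm1\pmod 5$ with $D\ne-4$.*

This applies, for instance, at $q=e^{-4\pi}$. The discriminant $-4$ must be excluded: $\widehat H\eta^3$ has weight $2$ on $\mathrm{SL}_2(\mathbb Z)$, so $\widehat H(i)=0$.

Several ingredients come from earlier work. Eguchi and Sugawara [7] wrote completed Appell–Lerch sums as Gaussian lattice sums, and Lemma 2.2 is a form of their formula. Rodriguez Villegas and Zagier [17] expressed central values of Hecke $L$-series through CM values of theta functions, and (2.5) is a version of their factorization formula. Theorem 1.2 may be viewed as a counterpart of their results for root number $-1$. Our use of $p$-adic logarithms and of an auxiliary CM form follows Rubin [19] and Bertolini, Darmon and Prasanna [1, 2].

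The closest transcendence results known to us are those of Bruinier and Ono [4] and of Choi and Lim [6]. The former concern Fourier coefficients of harmonic Maass forms whose shadows are orthogonal to unary theta series. The latter concern values of harmonic Maass forms of weight $0$ on Hecke orbits.

## 2. Theta series and Hecke–Rogers sums

This section contains the three identities on which the proofs rest. Let $\varphi$ and $\psi$ have level $N$, with no condition on parity. For $m,n\in N^{-1}\mathbb Z$ put $\lambda=m\tau+n$ and

$$W(m,n)=\frac1N\sum_{x\in N^{-1}\mathbb Z/N\mathbb Z}\varphi(x)\psi(x+m)\,e\big(-n(x+m/2)\big). \tag{2.1}$$

The function $W$ has period $2N$ in each variable.

**Lemma 2.1.** *Fix $m$ and write $x'=x+m$. For $z_1,z_2\in\mathbb C$,*

$$\begin{aligned}&e^{\pi(z_1^2+z_2^2)/2y}\sum_x\varphi(x)\psi(x')\,e\Big(\frac{x'^2\tau-x^2\bar\tau}2+x'z_1+xz_2\Big)\\&\qquad=\frac1{\sqrt{2y}}\sum_nW(m,n)\exp\Big(-\frac\pi{2y}\big(|\lambda|^2+2\bar\lambda z_1+2\lambda z_2+2z_1z_2\big)\Big).\end{aligned} \tag{2.2}$$

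*Proof.* Put $s=x+m/2$. The exponential in the left-hand sum equals

$$e^{-\pi ym^2/2+\pi im(z_1-z_2)}\,e^{-2\pi ys^2}\,e\big(s(m\operatorname{Re}\tau+z_1+z_2)\big).$$

The periodic measure $\sum_x\varphi(x)\psi(x')\delta_{x+m/2}$ has Fourier series $\sum_nW(m,n)e(ns)$. Now apply Poisson summation, using $\int_{\mathbb R} e^{-2\pi ys^2}e(sz)\,ds=(2y)^{-1/2}e^{-\pi z^2/2y}$. ∎

We next convert a Hecke–Rogers sum into a sum over a definite lattice. Define

$$S(\tau)=\sum_{0<x<N}\varphi(x)\psi(x)\Big(1-\frac{2x}N\Big)+\sum_{x\ne x'}\big(\operatorname{sgn}(x'-x)+\operatorname{sgn}x\big)\varphi(x)\psi(x')q^{(x'^2-x^2)/2},$$

$$Z(\tau)=\frac i\pi\sum_{(m,n)\ne(0,0)}W(m,n)\frac{e^{-\pi|\lambda|^2/2y}}{\lambda}.$$

Only pairs with $|x'|>|x|$ contribute to the double sum in $S$, so it converges.

**Lemma 2.2.** *We have*

$$Z=S-\theta_\psi R_\varphi. \tag{2.3}$$

*Moreover, $Z$ transforms with weight $1$ under $\Gamma(2N^2)$ and has polynomial growth at the cusps.*

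*Proof.* Setting $z_1=0$ and $z_2=-2iyr$ in (2.2), with $r$ real, gives

$$\sum_x\varphi(x)\psi(x')q^{(x'^2-x^2)/2}\sqrt{2y}\,e^{-2\pi y(r-x)^2}=\sum_nW(m,n)e^{-\pi|\lambda|^2/2y}e(\lambda r).$$

If $m\neq0$, integrate over the half-line $mr>0$. The terms of $Z$ with this $m$ then add up to

$$\sum_x\varphi(x)\psi(x')q^{(x'^2-x^2)/2}\big(\operatorname{sgn}m+\operatorname{erf}(\sqrt{2\pi y}\,x)\big).$$

This is the part of $S-\theta_\psi R_\varphi$ with $x'-x=m$.

If $m=0$, integrate over $\mathbb R$ against $\operatorname{sgn}(r)e^{-\epsilon|r|}$ and let $\epsilon\to0^+$. The right side tends to the sum of the terms of $Z$ with $m=0$. The left side equals

$$\sum_x\varphi(x)\psi(x)\operatorname{sgn}(x)\Big(e^{\epsilon^2/8\pi y}e^{-\epsilon|x|}-2\sqrt{2y}\int_0^\infty e^{-2\pi y(r+|x|)^2}\cosh(\epsilon r)\,dr\Big).$$

By summing geometric series, the first part tends to the finite sum in $S$. By dominated convergence, the second tends to the part of $-\theta_\psi R_\varphi$ with $x'=x$. This proves (2.3).

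Finally, replacing $\tau$ by $\gamma\tau$, for $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with bottom row $(c,d)$, multiplies $Z$ by $c\tau+d$ and replaces $W(m,n)$ by $W((m,n)\gamma^{-1})$. The remaining claims follow. ∎

Take $\psi=1_{\mathbb Z}$. Then $\theta_\psi=\sum q^{n^2/2}$ has no zero in $\mathbb H$. By Lemma 2.2, $F_\varphi=S/\theta_\psi$ is a mock theta function with completion $F_\varphi-R_\varphi$. Note that $R_\varphi$ depends only on the odd part of $\varphi$.

For the third identity, let $d=(2\pi i)^{-1}\partial/\partial\tau$. Let $\partial=d-\kappa/4\pi y$ be the Maass–Shimura operator, which raises the weight from $\kappa$ to $\kappa+2$. Put

$$\theta_\varphi^{(2r)}=(2\partial)^r\theta_\varphi,\qquad\theta_\varphi^{(2r+1)}=(2\partial)^r\sum_x\varphi(x)xq^{x^2/2}.$$

Thus $\theta_\varphi^{(k)}$ has weight $k+1/2$.

**Lemma 2.3.** *Let $\tau\in\mathbb K\cap\mathbb H$, and put*

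$$\Theta_\tau(w)=\sum_{m,n}W(m,n)\,\bar\lambda\,e(|\lambda|^2w),\qquad\rho=\frac i{4y}.$$

*Then $\Theta_\tau$ is a theta series of $\mathbb K$ and $\rho\in\mathbb K$. Giving $\Theta_\tau$ weight $2$, we have, for $k\ge0$,*

$$Z(\tau)=\frac i\pi I(\Theta_\tau,\rho), \tag{2.4}$$

$$(\partial^k\Theta_\tau)(\rho)=\sqrt{2y}\,(-2iy)^{2k+1}\,\theta_\psi^{(k+1)}(\tau)\,\theta_\varphi^{(k)}(-\bar\tau). \tag{2.5}$$

*Proof.* We have $\lambda\in\mathbb K$ and $\rho=-1/(2(\tau-\bar\tau))\in\mathbb K$. Termwise integration gives (2.4).

By the heat equation, the function $T=e^{\pi z^2/2y}\sum_x\varphi(x)e(x^2\tau/2+xz)$ satisfies

$$(2\pi i)^{-2}T_{zz}=2\Big(dT-\frac{zT_z+T/2}{4\pi y}\Big).$$

Hence $T=\sum_k\theta_\varphi^{(k)}(\tau)(2\pi iz)^k/k!$. Sum (2.2) over $m$ and extract the coefficient of $z_1^{k+1}z_2^k$. On the left we get

$$\frac{(2\pi i)^{2k+1}}{k!\,(k+1)!}\,\theta_\psi^{(k+1)}(\tau)\,\theta_\varphi^{(k)}(-\bar\tau).$$

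On the right we get

$$\frac{(-\pi/y)^{2k+1}}{\sqrt{2y}}\sum_{m,n}W(m,n)\,\bar\lambda\,e(|\lambda|^2\rho)\sum_{j=0}^k\frac{(-y/\pi)^j|\lambda|^{2(k-j)}}{j!\,(k-j)!\,(k+1-j)!}.$$

In weight $2$ one has

$$\partial^k=\sum_{j=0}^k\frac{k!\,(k+1)!}{j!\,(k-j)!\,(k+1-j)!}\Big(\frac{-1}{4\pi\operatorname{Im}w}\Big)^jd^{k-j}.$$

Since $4\pi\operatorname{Im}\rho=\pi/y$, this yields (2.5). ∎

## 3. Singular values and elliptic logarithms

In this section we deduce Theorem 1.1 from Lemmas 2.2 and 2.3. We then combine it with the Gross–Zagier formula to obtain Theorem 1.2.

For a function $f$ of weight $\kappa$ we write $f[\tau]=f(\tau)/\eta(\tau)^{2\kappa}$. By the theory of complex multiplication [14], $f[\tau]$ is algebraic at CM points if $f$ is a weakly holomorphic modular form with algebraic coefficients. Also $\pi\eta(\tau)^2/\Omega\in\overline{\mathbb Q}^\times$ for $\tau\in\mathbb K\cap\mathbb H$.

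By Hecke's classical theory, the theta series of $\mathbb K$ are cusp forms of weight $2$, and their complex span is stable under $\mathrm{GL}_2^+(\mathbb Q)$. By orthogonality of ray class characters, it is the span of the forms $f_\chi(cw)$. Here $c\in\mathbb Q_{>0}$, and $f_\chi$ is the weight $2$ newform attached to a Hecke character $\chi$ of $\mathbb K$. Shimura [20] proved that the abelian variety $A_\chi$ of $f_\chi$ is isogenous over $\overline{\mathbb Q}$ to a power of $E$.

After rescaling $w$, a theta series $\Theta$ of $\mathbb K$ defines a differential $\omega=2\pi i\,\Theta(w)dw$ over $\overline{\mathbb Q}$ on the Jacobian $J$ of some $X_1(L)$. Shimura's theorem gives

$$\omega=\sum_j\beta_j\pi_j^*\omega_E,\qquad I(\Theta,\rho)=\sum_j\beta_ju_j. \tag{3.1}$$

Here the $\beta_j$ are algebraic, the $\pi_j:J\to E$ are homomorphisms over $\overline{\mathbb Q}$, and $u_j$ is a logarithm of $\pi_j((\rho)-(\infty))$. This point is algebraic when $\rho$ is a CM point.

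*Proof of Theorem 1.1.* Let $F$ have completion $F-R_\varphi$, and let $\psi$ be arbitrary. By (2.3),

$$\theta_\psi\widehat F-Z=\theta_\psi F-S.$$

The left side is modular of weight $1$, with at most exponential growth. The right side is holomorphic and has algebraic coefficients. Hence, with $\rho=i/4y$, (2.4) gives

$$\theta_\psi[\tau]\,\widehat F[\tau]-Z[\tau]\in\overline{\mathbb Q},\qquad Z[\tau]=\frac{i\Omega}{\pi\eta(\tau)^2}\cdot\frac{I(\Theta_\tau,\rho)}\Omega. \tag{3.2}$$

For $\psi=1_{\mathbb Z}$ the algebraic number $\theta_\psi[\tau]$ is nonzero, so $\widehat F[\tau]$ lies in the stated span. For general $t$, apply this at the point $t\tau$ and note that $\eta(t\tau)/\eta(\tau)$ is algebraic. The first assertion now follows from (3.1), since $\Omega$ is a logarithm of the origin.

Conversely, $1\in V(\tau)$, because $\eta$ is a mock theta function with zero shadow. Let $\Theta$ and $\rho$ be given, and write $c\rho=r+is$. Both $r$ and $t=1/(4sy)$ are rational. Putting $\lambda=mt\tau+n$, we find

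$$I(\Theta,\rho)=\sum_{(m,n)\neq(0,0)}W'(m,n)\frac{e^{-\pi|\lambda|^2/2ty}}\lambda,\qquad W'(m,n)=c^{-1}W(\lambda)e(r|\lambda|^2).$$

For suitable $N$, the product $e(mn/2)W'(m,n)$ is a function on $(N^{-1}\mathbb Z/N\mathbb Z)^2$. By Fourier inversion in $n$, it follows that $W'$ is a $\overline{\mathbb Q}$-linear combination of functions (2.1), with $\varphi$ and $\psi$ indicator functions of classes modulo $N$. For each such pair, apply (3.2) to $F_\varphi$ at the point $t\tau$. This places $I(\Theta,\rho)/\Omega$ in the span of $1$ and the singular values $\widehat F_\varphi(t\tau)/\eta(\tau)$. ∎

The choice of an auxiliary Hecke character in the next proof is modelled on [1].

*Proof of Theorem 1.2.* After an isogeny we may assume that $E$ has complex multiplication by the maximal order. Consider homomorphisms $\pi$ from Jacobians of modular curves to $E$ for which $\pi^*\omega_E$ is a combination of theta series of $\mathbb K$. Let $\mathcal P\subset E(\overline{\mathbb Q})\otimes\mathbb Q$ be the $\mathbb K$-span of the points $\pi((\rho)-(\infty))$ with $\rho\in\mathbb K\cap\mathbb H$.

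By Theorem 1.1, the logarithms of points of $\mathcal P$ lie in $\Omega V(\tau)$. By the theorem of Gross–Zagier and Kolyvagin, $E(\mathbb K)\otimes\mathbb Q$ has dimension one over $\mathbb K$. It therefore suffices to show that this space meets $\mathcal P$ nontrivially.

Let $\nu$ be the Hecke character of $E$, and fix a split prime ideal $\mathfrak l$ of $\mathbb K$. Let $\chi$ be a Hecke character with the same infinity type as $\nu$ and with conductor a power of $\mathfrak l$. Then $\xi=\nu/\chi$ has finite order, and its restriction to $\mathbb Q$ is inverse to the central character of $f_\chi$. Writing $\xi^c$ for the composite of $\xi$ with the conjugation of $\mathbb K$, we have

$$L(f_\chi/\mathbb K,\xi,s)=L(\nu,s)\,L(\nu',s),\qquad\nu'=\nu\,\xi^c/\xi. \tag{3.3}$$

The character $\chi$ is unramified at all nonsplit primes, so $f_\chi$ is a principal series at every finite prime. By the theorem of Tunnell and Saito [22, Theorem 1.3], the Shimura curve attached to $(f_\chi,\xi)$ is then the modular curve, and (3.3) has root number $-1$. Thus $\nu'$ has root number $+1$.

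Rohrlich [18] proved that, among the anticyclotomic twists of $\nu$ that have root number $+1$ and are unramified outside a fixed finite set, only finitely many have vanishing central value. Letting the conductor of $\chi$ grow, we can therefore arrange that $L(\nu',1)\ne0$.

Now (3.3) has a simple zero at $s=1$. The Gross–Zagier formula of [22, Theorem 1.2] gives a nonzero $\overline{\mathbb Q}$-linear combination of images of points of $\mathbb K\cap\mathbb H$, lying in the Mordell–Weil group over $\mathbb K$ of the twist of $A_\chi$ by $\xi$. By the Manin–Drinfeld theorem we may take the cusp $\infty$ as base point.

Work up to isogeny, with coefficients extended to $\overline{\mathbb Q}$. By (3.3) and Faltings' isogeny theorem, the twist is the direct sum of a factor of $E$ and a factor of $A_{\nu'}$. Since $L(\nu',1)\neq0$, the group $A_{\nu'}(\mathbb Q)$ is finite [13]. So is $A_{\nu'}(\mathbb K)$, because $A_{\nu'}$ is isogenous to its quadratic twist by $\mathbb K$.

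Our combination therefore projects to a nonzero element of $E(\mathbb K)\otimes\overline{\mathbb Q}$. The projection is a linear combination of homomorphisms $A_\chi\to E$ over $\overline{\mathbb Q}$, so this element also lies in $\mathcal P\otimes\overline{\mathbb Q}$. Hence $\mathcal P$ meets $E(\mathbb K)\otimes\mathbb Q$ nontrivially. ∎

## 4. Congruences at ordinary points

In this section we show that an algebraic singular value forces a congruence for derivatives of classical theta functions. We first recall some facts on modular forms modulo $p$. We then pass from complex logarithms to $p$-adic ones.

Fix a prime $p\ge5$ and an embedding $\iota:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. The words *integral* and *unit* refer to $\iota$, and $\equiv$ denotes congruence modulo the maximal ideal. A *form of level $M$*, where $24\mid M$, is a holomorphic modular form $f$ with algebraic coefficients such that $f[\tau]$ is invariant under $\Gamma(M)$.

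A CM point of discriminant $D$ is *ordinary* if $(D/p)=1$. By the theory of Deuring and Serre–Tate, its elliptic curve has ordinary reduction and is the canonical lift of that reduction. In particular,

$$\text{distinct values of } j \text{ at ordinary points are incongruent.} \tag{4.1}$$

Let $E_k$ be the normalized Eisenstein series, and put $E_2^*=E_2-3/\pi y$. Recall that $E_{p-1}\equiv1$ lifts the Hasse invariant and that $E_{p+1}\equiv E_2$. At an ordinary point, $E_{p-1}[\tau]$ is a unit. Katz [12, §8.0] showed that $E_2^*$ agrees there with the $p$-adic modular form $E_2$. Thus $E_2^*[\tau]$ is integral and

$$E_{p-1}[\tau]\,E_2^*[\tau]\equiv E_{p+1}[\tau]. \tag{4.2}$$

**Lemma 4.1.** *Let $f$ be a form of weight $\kappa$ and level $M$ prime to $p$, with integral coefficients.*

(i) *At every CM point, $f[\tau]$ is integral. If $f\not\equiv0$, then the condition $f[\tau]\equiv0$ confines $j(\tau)$ to at most $\kappa M^3/12$ residue classes.*

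(ii) *For each $r\ge0$ there is an integral form $f_r\equiv d^rf$, of weight $\kappa+r(p+1)$ and on the same group as $f$, such that at every ordinary point $(\partial^rf)[\tau]$ is integral and*

$$E_{p-1}[\tau]^r\,(\partial^rf)[\tau]\equiv f_r[\tau].$$

*Proof.* By the $q$-expansion principle [11], each conjugate $f[\gamma\tau]$, with $\gamma\in\Gamma(M)\backslash\mathrm{SL}_2(\mathbb Z)$, has an integral expansion. Its reduction is nonzero if $f\not\equiv0$. The symmetric functions of the conjugates are therefore polynomials in $j$ with integral coefficients. Since $j(\tau)$ is integral, so is every $f[\gamma\tau]$. The product of the conjugates is a polynomial in $j$ of degree at most $\kappa M^3/12$, and its reduction is nonzero if $f\not\equiv0$. This proves (i).

For (ii), use the Serre derivative $df-\kappa E_2f/12$ and the relation $12\,dE_2=E_2^2-E_4$. Both are unchanged when $d$ and $E_2$ are replaced by $\partial$ and $E_2^*$. By induction,

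$$d^rf=\sum_{j\le r}G_jE_2^j,\qquad\partial^rf=\sum_{j\le r}G_j(E_2^*)^j,$$

with the same integral forms $G_j$. By (4.2) we may take $f_r=\sum_jG_jE_{p+1}^jE_{p-1}^{r-j}$. ∎

The $p$-adic primitive in the next proof is the one used in [2].

**Lemma 4.2.** *Let $\Theta=\sum a(n)q^n$ be a theta series of $\mathbb K$ on $\Gamma_1(L)$, where $L\ge5$ and $p\nmid L$. Suppose that $\Theta$ is fixed by the diamond operator $\langle p\rangle$. Suppose also that the $a(n)$ are integral and lie in a number field $\mathbb L$ in which $p$ splits completely. If $\rho\in\mathbb K\cap\mathbb H$ is ordinary and $I(\Theta,\rho)/\Omega$ is algebraic, then*

$$(\partial^{p-2}\Theta)[\rho]\equiv0.$$

*Proof.* We use the model of $X_1(L)$ over $\mathbb Z[1/L]$ on which the cusp $\infty$ is rational, so that $\omega$ is defined over $\mathbb L$. Put $P=(\rho)-(\infty)$.

We first find an abelian subvariety on which $\omega$ vanishes. In (3.1), take $\pi_1,\dots,\pi_n$ to be a $\mathbb K$-basis of $\operatorname{Hom}(J,E)\otimes\mathbb Q$. Choose it so that $\pi_{r+1},\dots,\pi_n$ span the homomorphisms that send $P$ to a torsion point. Then $u_j\in\mathbb K\Omega$ for $j>r$, while $\Omega,u_1,\dots,u_r$ are linearly independent over $\mathbb K$.

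Masser's theorem [15] states that logarithms of algebraic points of $E$ which are linearly independent over $\mathbb K$ are linearly independent over $\overline{\mathbb Q}$. Hence $\beta_1=\dots=\beta_r=0$. So $\omega$ vanishes on the identity component of $\bigcap_{j>r}\ker\pi_j$, and this abelian subvariety contains a positive multiple of $P$.

The differential $\omega$ descends to $J'=J/(\langle p\rangle-1)J$. Let $\alpha:X_1(L)\to J'$ be the map $x\mapsto(x)-(\infty)$. Let $B\subset J'$ be the image of the sum of the conjugates over $\mathbb L$ of the subvariety just found. Then $B$ is defined over $\mathbb L$, and $\omega$ vanishes on $B$. Moreover, $B$ contains a positive multiple of $\alpha(\rho^\sigma)$ for every $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb L)$.

From now on let $\sigma$ be a Frobenius element at $\iota$. It fixes $\mathbb L$, since $p$ splits completely. As $\langle p\rangle=1$ on $J'$, the Eichler–Shimura relation on the reduction of $J'$ reads

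$$p-T_p\,\mathrm{Fr}+\mathrm{Fr}^2=0. \tag{4.3}$$

So $T_p$ acts as $\sigma+p\sigma^{-1}$ on the $\ell$-adic Tate module for $\ell\ne p$. It follows that $T_pB\subset B$.

We next construct a $p$-adic modular function that vanishes at $\rho$. Let $\operatorname{Spf}\mathcal R$ be the $p$-adic completion of $X_1(L)$ over $\mathbb Z_p$ with the supersingular points removed. Let $\Phi$ be its canonical lift of Frobenius, which sends $q$ to $q^p$ [11]. By (4.3), the morphism

$$\Psi=p\,\alpha-T_p\circ\alpha\circ\Phi+\alpha\circ\Phi^2:\ \operatorname{Spf}\mathcal R\to J'$$

is zero modulo $p$. Let $\log_\omega$ be the $p$-adic analytic homomorphism on $J'$ with differential $\omega$. Its power series converges on the kernel of reduction modulo $p$, so

$$G=p^{-1}\log_\omega\circ\,\Psi\in\mathcal R[1/p].$$

Near $\infty$ we have $\log_\omega\circ\,\alpha=\sum a(n)q^n/n$, and $T_p$ replaces $a(n)$ by $a(pn)+pa(n/p)$. The $q$-expansion of $G$ is therefore

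$$\sum_{p\nmid n}\frac{a(n)}nq^n\equiv d^{p-2}\Theta.$$

Let $\Theta_{p-2}$ be the form of weight $p(p-1)$ given by Lemma 4.1(ii). Since $\mathcal R/p\mathcal R$ embeds in $\mathbb F_p[[q]]$, we obtain

$$G-\Theta_{p-2}/E_{p-1}^p\in p\mathcal R.$$

The point $\rho$ is a canonical lift, so $\Phi(\rho)=\rho^\sigma$ and $\Phi^2(\rho)=\rho^{\sigma^2}$. Thus a positive multiple of $\Psi(\rho)$ lies in $B$, and $G(\rho)=0$. We conclude that $\Theta_{p-2}[\rho]\equiv0$, and Lemma 4.1(ii) gives the result. ∎

We now return to mock theta functions.

**Lemma 4.3.** *Let $\varphi$ and $\psi$ have level $N$ prime to $p$ and integral values, and let $W$ be given by (2.1). Suppose that $W(pm,pn)=W(m,n)$ for all $m,n\in N^{-1}\mathbb Z$. Suppose also that, for some root of unity $\zeta$, the values of $\zeta W$ lie in a number field in which $p$ splits completely. Let $F$ have completion $F-R_\varphi$. If $\tau$ is ordinary and $\widehat F[\tau]$ is algebraic, then*

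$$\theta_\psi^{(p-1)}[\tau]\cdot\theta_\varphi^{(p-2)}[-\bar\tau]\equiv0. \tag{4.4}$$

*Proof.* By (3.2), $Z[\tau]$ is algebraic. This number and both factors in (4.4) are invariant under some $\Gamma(M)$ with $p\nmid M$. That group surjects onto $\mathrm{SL}_2(\mathbb F_p)$. We may therefore assume that $\tau=(-b+\sqrt D)/2a$ is the root of a primitive integral form of discriminant $D$ with $p\nmid a$.

Put

$$\Theta(w)=\zeta\,\Theta_\tau(aN^2w),\qquad\rho'=\frac{\rho}{aN^2}=\frac i{2N^2\sqrt{|D|}}.$$

The exponent $aN^2|\lambda|^2$ is an integral quadratic form of discriminant $D$ in the integers $Nm$ and $Nn$. By the transformation law of theta series [21, Proposition 2.1], $\Theta$ is a form on some $\Gamma_1(L)$, where every prime factor of $L$ divides $2ND$. The same law shows that $\langle p\rangle$ multiplies $\Theta$ by $(D/p)$ and replaces $W(m,n)$ by $W(pm,pn)$. So $\langle p\rangle$ fixes $\Theta$.

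The coefficients of $\Theta$ are integral, and they lie in a field in which $p$ splits completely. The point $\rho'$ has discriminant $16N^4D$, so it is ordinary. By (3.2), $I(\Theta,\rho')/\Omega$ is algebraic. Lemma 4.2 now gives $(\partial^{p-2}\Theta)[\rho']\equiv0$.

It remains to apply (2.5) with $k=p-2$ and to compare normalizations. The numbers $aN^2$ and $2y=\sqrt{|D|}/a$ are units. Furthermore,

$$\eta(\rho')=\big(2N^2\sqrt{|D|}\big)^{1/2}\,\eta\big(2N^2(2a\tau+b)\big),\qquad-\bar\tau=\frac{a\tau+b}a.$$

For integers $r,s,l$ with $r,l>0$ and $p\nmid rl$, the quotient $\eta((r\tau+s)/l)/\eta(\tau)$ is a unit [14, Chapter 12]. Hence $\eta(\rho')/\eta(\tau)$ and $\eta(-\bar\tau)/\eta(\tau)$ are units, and (4.4) follows. ∎

## 5. Transcendence of singular values

We prove Theorem 1.3 by letting the embedding $\iota$ vary in (4.4) and counting zeros.

*Proof of Theorem 1.3.* We may assume that $t=1$. Indeed, $\eta(t\tau)/\eta(\tau)$ is algebraic, and the discriminant $D'$ of $t\tau$ differs from $D$ by a square involving only primes that occur in $t$. The modular equation relating $j(\tau)$ and $j(t\tau)$ gives $h(D)\ll_th(D')$.

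Let $\varphi$ have level $N$, and take $\psi=1_{\mathbb Z}$. Choose a multiple $M$ of $24N^2$ such that $\theta_\psi$ and $\theta_\varphi^{(1)}$ have level $M$, and such that every nonzero value of $\varphi$ is a unit of $\mathbb Z[e(1/M),1/M]$.

Let $\widehat F[\tau]$ be algebraic at a point of discriminant $D$, and let $p\equiv1\pmod M$ with $(D/p)=1$. The values of $W$ lie in $\mathbb Q(e(1/M))$, where $p$ splits completely, and $W(pm,pn)=W(m,n)$ by periodicity. So (4.4) holds for every $\iota$.

By Lemma 4.1(ii) there are forms $f$ and $f'$ of level $M$ and weight at most $p^2$, with coefficients in $\mathbb Q(e(1/M))$, such that for every $\iota$

$$f\equiv\sum_{x\in\mathbb Z}x^{p-1}q^{x^2/2},\qquad f'\equiv\sum_x\varphi(x)x^{p-2}q^{x^2/2},\qquad f[\tau]\,f'[-\bar\tau]\equiv0. \tag{5.1}$$

Clearly $f\not\equiv0$. Since $\varphi$ is odd and nonzero, there is an $x_0$ with $0<x_0<N$ and $\varphi(x_0)\ne0$. As $p>N^2$, the coefficient $2\varphi(x_0)x_0^{p-2}$ is a unit. Thus $f'\not\equiv0$.

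Put $\mathbb L=\mathbb K(e(1/M))$, and fix the restriction of $\iota$ to $\mathbb L$. The numbers $j(\tau)$ and $j(-\bar\tau)$ generate the same ring class field, of degree $h(D)$ over $\mathbb K$. So the fixed embedding has at least $h(D)/M$ extensions to $\mathbb L(j(\tau))$. By (4.1), these extensions give pairwise incongruent values of $j(\tau)$, and also of $j(-\bar\tau)$.

For each extension, (5.1) shows that $f[\tau]\equiv0$ or $f'[-\bar\tau]\equiv0$. By Lemma 4.1(i), each alternative occurs at most $p^2M^3/12$ times. Hence $h(D)\le M^4p^2/6$, which proves (1.1).

For (a) and (b) we use Siegel's bound $h(D)\gg|D|^{1/3}$. It suffices to find a prime $p$ as in (1.1) that is bounded by a power of $\log|D|$.

Fix $\mathbb K$, with discriminant $D_0$. By the prime number theorem in arithmetic progressions, there is a prime $p\equiv1\pmod{MD_0}$ with $p\nmid D$ and $p\ll_{M,D_0}\log|D|$. This proves (a).

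For (b), the zero-free half-plane $\operatorname{Re}s>7/8$ of [16] and the explicit formula give

$$\sum_{p\le X}\chi(p)\log p=\delta_\chi X+O\big(X^{7/8}\log^2(QX)\big)$$

for every character $\chi$ modulo $Q$. Here $\delta_\chi$ is $1$ if $\chi$ is principal and $0$ otherwise. By orthogonality,

$$\sum_{\substack{p\le X\\p\equiv1\ (M)}}\Big(1+\Big(\frac Dp\Big)\Big)\log p\ge\frac XM-O_M\big(X^{7/8}\log^2(|D|X)\big).$$

The primes dividing $D$ contribute at most $\log|D|$. For large $|D|$ there is therefore a suitable prime $p\le(\log|D|)^{17}$. ∎

## 6. Singular values of $K(-1;q)$

For the shadow $\eta^3$ no counting is needed, because the congruence (4.4) can be solved explicitly at $p=5$.

*Proof of Theorem 1.4.* After scaling $F$, we may assume that $t=1$ and that $\varphi$ is supported on $\frac12+\mathbb Z$, with $\varphi(x)=\sin\pi x$ there. Then $\theta_\varphi^{(1)}=\eta^3$. Take $N=2$ and $p=5$. Let $\psi$ be any of

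$$1_{1/2+\mathbb Z},\qquad1_{\mathbb Z},\qquad(-1)^x1_{\mathbb Z},$$

so that $\theta_\psi$ is one of Jacobi's functions $\vartheta_2,\vartheta_3,\vartheta_4$.

We check the hypotheses of Lemma 4.3. For $m,n,x\in\frac12\mathbb Z$ we have $4m\in2\mathbb Z$ and $4nx,12mn\in\mathbb Z$. Hence (2.1) gives $W(5m,5n)=W(m,n)$. In each case $W$ is supported on a single coset of $\mathbb Z^2$. So either $W$ or $e(1/8)W$ takes values in $\mathbb Q(i)$, where $5$ splits.

Suppose that $\widehat F[\tau]$ is algebraic, where $(D/5)=1$ and $D\ne-4$. Then (4.4) holds for all three $\psi$. We have $\theta_\varphi^{(3)}=\eta^3E_2^*/4$, so (4.2) gives

$$4\,E_4[-\bar\tau]\,\theta_\varphi^{(3)}[-\bar\tau]\equiv E_6[-\bar\tau].$$

The square of the right side is $j(-\bar\tau)-j(i)$, which is a unit by (4.1). It follows that

$$(\partial^2\vartheta_k)[\tau]\equiv0\qquad(k=2,3,4). \tag{6.1}$$

Modulo $5$, Fermat's theorem gives

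$$4\,d^2\vartheta_k\equiv\vartheta_k-\vartheta_k^{25}\equiv\vartheta_k\big(E_4^3-\vartheta_k^{24}\big).$$

The last form has weight $25/2$, as does the form $(\vartheta_k)_2$ of Lemma 4.1(ii). It therefore differs from $4(\vartheta_k)_2$ by $5$ times an integral form. The numbers $\vartheta_k[\tau]$ are units, because they are integral and $\vartheta_2\vartheta_3\vartheta_4=2\eta^3$. Thus (6.1) and Lemma 4.1 yield

$$\vartheta_2[\tau]^{24}\equiv\vartheta_3[\tau]^{24}\equiv\vartheta_4[\tau]^{24}.$$

Let $s$ be the reduction of $\vartheta_2^4(\tau)/\vartheta_3^4(\tau)$. Since $\vartheta_2^4+\vartheta_4^4=\vartheta_3^4$, we get $s^6=(1-s)^6=1$. In characteristic $5$ this implies

$$1=(1-s)(1-s^5)=(1-s)(1-s^{-1}),$$

so $s^2-s+1=0$. But $E_4=\vartheta_2^8-\vartheta_2^4\vartheta_3^4+\vartheta_3^8$, and hence $E_4[\tau]\equiv0$. This is impossible, since $E_4=E_{p-1}$ is a unit at an ordinary point. ∎
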